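\documentclass{article}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{dfn}{Definition}[section]
\newtheorem{them}[dfn]{Theorem}
\newtheorem{lem}[dfn]{Lemma}
\newtheorem{prp}[dfn]{Proposition}
\newtheorem{cla}[dfn]{Claim}
\newtheorem{Que}[dfn]{Question}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\htop}{h_{\mathrm{top}}}

\title{Quadratic growth of positive hyperbolic orbits in three-dimensional Reeb flows}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
A nondegenerate Reeb flow on a closed connected three-manifold has either two or infinitely many simple periodic orbits. In the second case it is known to have a simple positive hyperbolic orbit, and to have infinitely many if all stable and unstable manifolds meet transversely. We prove, with no transversality assumption, that the number of simple positive hyperbolic orbits of period at most $T$ is at least $cT^2$ for some $c>0$ and all large $T$. This answers a question of Asaoka and Shibata, and it settles the nondegenerate case of the conjecture that a three-dimensional Reeb flow has either two simple orbits or at least quadratic orbit growth. We also construct a nondegenerate contact form on $S^3$ whose orbit growth is exactly quadratic, so the order of the bound is optimal. The main tools are broken book decompositions, the Poincar\'e--Birkhoff theorem in an annular cover, and action minimizing orbits near cycles of saddle connections.
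\end{abstract}

\tableofcontents

\section{Introduction}

\subsection{Background and main results}

Throughout the paper, $(Y,\lambda)$ is a closed connected three-manifold with a $C^\infty$ contact form. Its Reeb vector field $X$ is defined by $\lambda(X)=1$ and $d\lambda(X,\cdot)=0$, and $\phi^t$ denotes the flow of $X$. A periodic orbit is \emph{simple} if it is not a multiple cover, and orbits which differ by a shift of time are identified. The form $\lambda$ is \emph{nondegenerate} if no periodic orbit, simple or not, has $1$ as an eigenvalue of its linearized return map. This map has determinant one. An orbit is \emph{positive hyperbolic}, \emph{elliptic} or \emph{negative hyperbolic} according as the trace lies in $(2,\infty)$, $(-2,2)$ or $(-\infty,-2)$. We put
\begin{align*}
N(T)&=\#\{\text{simple orbits of period at most }T\},\\
N_+(T)&=\#\{\text{simple positive hyperbolic orbits of period at most }T\}.
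\end{align*}
These numbers are finite when $\lambda$ is nondegenerate.

Taubes \cite{Ta} proved that a periodic orbit always exists. For nondegenerate forms, work of Hutchings--Taubes, Cristofaro-Gardiner--Hutchings--Pomerleano and Colin--Dehornoy--Rechtman led to the following alternative.

\begin{them}[\cite{HT,CHP,CDR}]\label{twoinf}
A nondegenerate $(Y,\lambda)$ has either exactly two or infinitely many simple orbits. In the first case both orbits are elliptic and $Y$ is $S^3$ or a lens space.
\end{them}

In \cite{CHP} a simple positive hyperbolic orbit was found when $b_1(Y)>0$, and it was asked whether one exists whenever $Y$ is neither $S^3$ nor a lens space. Shibata studied the case $b_1(Y)=0$ by means of embedded contact homology (ECH).

\begin{them}[\cite{S1}]\label{source}
If $(Y,\lambda)$ is nondegenerate, $b_1(Y)=0$, and there are infinitely many simple orbits of which at least one is elliptic, then there is a simple positive hyperbolic orbit.
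\end{them}

This has recently been improved in two directions. A nondegenerate form is called \emph{strongly nondegenerate} if all stable and unstable manifolds of hyperbolic orbits meet transversely.

\begin{them}\label{known}
Let $(Y,\lambda)$ be nondegenerate, with at least three simple orbits.
\begin{enumerate}
\item {\rm(Shibata \cite{S2})} There is a simple positive hyperbolic orbit.
\item {\rm(Asaoka--Shibata \cite{AS})} If $\lambda$ is strongly nondegenerate, there are infinitely many.
\end{enumerate}
\end{them}

The first part answers the question of \cite{CHP}. The second part is a partial answer to the next one.

\begin{Que}[\cite{AS}]\label{ques}
Does every nondegenerate $(Y,\lambda)$ with infinitely many simple orbits have infinitely many simple positive hyperbolic orbits?
\end{Que}

Our main theorem answers Question \ref{ques} affirmatively and gives a rate of growth. It contains Theorems \ref{source} and \ref{known}.

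\begin{them}\label{main}
Let $(Y,\lambda)$ be a closed connected nondegenerate contact three-manifold with at least three simple orbits. Then
\begin{equation}\label{quad}
\liminf_{T\to\infty}\frac{N_+(T)}{T^2}>0 .
\end{equation}
\end{them}

The function $T^2$ cannot be replaced by one which grows faster.

\begin{them}\label{sharp}
There are a nondegenerate contact form on $S^3$ and constants $c,C>0$ such that $cT^2\le N_+(T)\le N(T)\le CT^2$ for all large $T$. The form can be taken to come from a strictly convex hypersurface in $\R^4$.
\end{them}

To our knowledge, Theorem \ref{main} is new even with $N$ in place of $N_+$. It is conjectured that every Reeb flow on a closed connected three-manifold has either two simple orbits or at least quadratic growth of $N(T)$; see \cite{OP}. Quadratic lower bounds were proved by Hryniewicz, Momin and Salom\~ao \cite{HMS} for flows on the tight $S^3$ with a nonresonant Hopf link of orbits, and by Albach \cite{Al} for reversible geodesic flows on $S^2$. Theorem \ref{main} proves the conjecture for all nondegenerate forms. It is also suggested in \cite{OP} that integrable systems can be perturbed to systems with exactly quadratic growth, and Theorem \ref{sharp} does this among Reeb flows.

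A degenerate form may have infinitely many simple orbits and no hyperbolic one; the form $\lambda_u$ of Section \ref{secsharp} is an example. The following version of Theorem \ref{main} still makes sense, and we leave it open.

\begin{Que}
Let $\lambda$ be a possibly degenerate contact form on $Y$ with at least three simple orbits. Does the number of simple orbits whose linearized return map has trace at least $2$ grow at least quadratically?
\end{Que}

\subsection{Idea of the proofs and organization of the paper}

In contrast to \cite{S1,S2}, we use ECH only through the results of \cite{CDR}. As in \cite{AS}, we take a broken book decomposition and distinguish two cases, according to whether its broken binding is empty. Section \ref{secprelim} collects the results which we quote.

In Section \ref{secbirk} the flow has a Birkhoff section. We may assume that its entropy is zero. After the section is punctured along two suitable periodic orbits, a power of the return map is isotopic to a nontrivial product of Dehn twists. We then apply the Poincar\'e--Birkhoff theorem in the annular cover associated with a twisting curve. This use of the cover comes from Le Calvez and Sambarino \cite{LS,LC} and appears also in \cite{AS}; counting the resulting orbits by fractions goes back to Neumann \cite{Ne}. What has to be added is that the fixed points of index $-1$ give distinct \emph{simple} orbits, since an even cover of a negative hyperbolic orbit also has index $-1$.

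Sections \ref{secbroken}--\ref{secentropy} treat a nonempty broken binding. Under strong nondegeneracy there is a transverse heteroclinic cycle, and hence a horseshoe. In general, invariant manifolds may touch or coincide. We show that either coincident invariant manifolds form a cycle which nearby trajectories can follow on one side, or the entropy is positive. We call such a cycle a polycycle. Section \ref{secbroken} sets up this alternative.

In Section \ref{secpoly} we write the return map near a polycycle as a composition of monotone twist maps with unbounded twist. Unbounded twisting near coincident invariant manifolds has been used before to find periodic orbits, for example by de Paulo and Salom\~ao \cite{dPS}. Our maps have no invariant annulus a priori, but we show that Aubry--Mather minimizers (see \cite{Ba}) with large rotation number stay in their domain. These minimizers are positive hyperbolic, and there are quadratically many of them.

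In Section \ref{secentropy} we assume that there is no polycycle and construct a topological horseshoe, in the spirit of \cite{BW,KY}. The distinction between coincident and crossing invariant manifolds is taken from \cite[Section 4]{CDR}, and the comparison of areas bounded by disjoint circles in the pages goes back to Hofer, Wysocki and Zehnder \cite{HWZ}. We need a version which keeps track of the two sides of each invariant manifold, and we prove it directly from Stokes' theorem.

Finally, in Section \ref{secsharp} we prove Theorem \ref{sharp}. We start from an integrable flow and replace its rational tori, one at a time, by thin integrable island chains.

\section{Preliminaries}\label{secprelim}

\subsection{Transverse surfaces and broken books}

\begin{dfn}
A \emph{transverse system} is a pair $(K,\Sigma)$, where $K$ is a finite union of simple orbits and $\Sigma\subset Y\setminus K$ is an embedded surface transverse to $X$. We require $\Sigma$ to be the interior of a compact, possibly disconnected, immersed surface whose boundary is mapped into $K$.
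\end{dfn}

The surface $\Sigma$ is closed in $Y\setminus K$, and $d\lambda$ is an area form on it of finite total area. By Stokes' theorem no component of $\Sigma$ is compact. Let $f$ be the partially defined first return map of $\Sigma$. Let $D_n\subset\Sigma$ be the domain of $f^n$, with $D_0=\Sigma$, and let $\tau_n\colon D_n\to[0,\infty)$ be the time of the $n$-th return. By transversality $D_n$ is open, $\tau_n$ is smooth, and $f^n$ is a diffeomorphism from $D_n$ onto an open subset of $\Sigma$. Since the flow preserves $\lambda$ and $\lambda(X)=1$,
\begin{equation}\label{exact}
(f^n)^*\lambda-\lambda=d\tau_n\quad\text{on }D_n .
\end{equation}
Because $\Sigma$ is transverse to $X$ and closed in the invariant set $Y\setminus K$, we also have
\begin{equation}\label{proper}
z_j\in D_n,\quad z_j\to z\in\Sigma\setminus D_n\quad\Longrightarrow\quad\tau_n(z_j)\to\infty .
\end{equation}
Consequently, a map $z\mapsto\phi^{t(z)}(z)$ from a connected subset of $\Sigma$ to $\Sigma$, with $t$ continuous and positive, is the restriction of a single power of $f$.

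\begin{them}[\cite{CDR}]\label{cdr}
Every nondegenerate $(Y,\lambda)$ has a transverse system $(K,\Sigma)$ of one of the following two kinds.
\begin{enumerate}
\item[\rm(I)] $\Sigma$ is connected, and for some $T_0>0$ every trajectory segment of length $T_0$ in $Y\setminus K$ meets $\Sigma$.
\item[\rm(II)] There is a nonempty union $K_b\subset K$ of hyperbolic orbits such that:
\begin{enumerate}
\item[\rm(a)] every trajectory in $Y\setminus K$ meets $\Sigma$;
\item[\rm(b)] a trajectory in $Y\setminus K$ which avoids $\Sigma$ for all large positive (resp.\ negative) times lies in the stable (resp.\ unstable) manifold of an orbit in $K_b$;
\item[\rm(c)] sufficiently small local stable and unstable manifolds of the orbits in $K_b$ are disjoint from $\Sigma$.
\end{enumerate}
\end{enumerate}
\end{them}

This is what we need from \cite[Theorem 1.1]{CDR}, which says that $X$ is $\partial$-strongly carried by a broken book decomposition. Here $K$ is the binding and $K_b$ is its broken part. If $K_b$ is empty, each page is a Birkhoff section, and $\Sigma$ is the interior of one of them. Otherwise $\Sigma$ is the union of the interiors of the finitely many rigid pages. For (a) and (b) see also \cite[Section 2]{CM}. Property (c) holds because the local invariant manifolds lie inside the hyperbolic sectors of the broken book \cite[Section 2.4]{CDR}.

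\subsection{Topological entropy}

We write $\htop(X)$ for the topological entropy of the flow. The next proposition is a standard consequence of Katok's theorem; compare \cite{AS}.

\begin{prp}\label{katok}
If $\lambda$ is nondegenerate and $\htop(X)>0$, then $N_+(T)\ge e^{cT}$ for some $c>0$ and all large $T$. In particular \eqref{quad} holds.
\end{prp}

\begin{proof}[\bf Proof of Proposition \ref{katok}]
By Katok's theorem \cite{Ka}, in its version for flows \cite{LY}, there is a horseshoe. Thus there is a compact hyperbolic invariant set with a totally disconnected cross-section, whose first return map is an irreducible subshift of finite type with positive entropy (see \cite{Bow}). Orient the unstable line bundle over the cross-section. Whether the return map preserves this orientation is a locally constant sign. After recoding, the subshift is the edge shift of a finite graph and the sign depends only on the edge.

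As the entropy is positive, some vertex has two distinct first return loops $u,v$. In a primitive cyclic binary word of length $n\ge2$, replace $0$ by $uu$ and $1$ by $vv$. The result is a primitive closed path of sign $+1$, from which the word can be recovered. It represents a simple positive hyperbolic orbit of period $O(n)$. The number of such words is asymptotic to $2^n/n$.
\end{proof}

\begin{lem}\label{abramov}
Let $(K,\Sigma)$ be a transverse system. Suppose that $f$ has an invariant Borel probability measure of positive entropy for which $\tau_1$ is essentially bounded. Then $\htop(X)>0$.
\end{lem}

\begin{proof}[\bf Proof of Lemma \ref{abramov}]
The suspension of the measure under the roof $\tau_1$ is a finite invariant measure of the flow. Its normalization has positive entropy by Abramov's formula, and the variational principle applies.
\end{proof}

\subsection{Homeomorphisms of surfaces}

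We use the Nielsen--Thurston classification in the following form; see \cite[Chapters 7 and 13]{FM} and \cite[Section 7]{Boy}. The first alternative holds whenever there is a pseudo-Anosov component.

\begin{them}\label{nt}
Let $\bar f$ be an orientation preserving homeomorphism of a closed connected oriented surface $S$, and let $Z$ be a finite invariant set with $\chi(S\setminus Z)<0$. Then at least one of the following holds.
\begin{enumerate}
\item $\htop(\bar f)>0$.
\item $\bar f$ is isotopic relative to $Z$ to a homeomorphism of finite order.
\item A positive power of $\bar f$ is isotopic relative to $Z$ to a product of nonzero powers of Dehn twists along a nonempty family of disjoint, pairwise nonisotopic simple closed curves in $S\setminus Z$, none of which bounds a disc or a once-punctured disc.
\end{enumerate}
\end{them}

We also use the topological form of the Poincar\'e--Birkhoff theorem, which goes back to Birkhoff and Ker\'ekj\'art\'o; see \cite{Gu}.

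\begin{them}\label{pb}
Let $h$ be a homeomorphism of the closed annulus which is isotopic to the identity, and let $\tilde h$ be a lift to the universal cover which moves the two boundary lines in opposite directions. If every essential simple closed curve in the interior meets its image under $h$, then $\tilde h$ has a fixed point.
\end{them}

Both of our quadratic bounds come from the following classical count, valid for every bounded interval $J$ of positive length:
\begin{equation}\label{farey}
\#\{p/q\in J\mid \gcd(p,q)=1,\ 1\le q\le Q\}\sim\frac{3|J|}{\pi^2}\,Q^2\qquad(Q\to\infty).
\end{equation}

\section{The case that there is a Birkhoff section}\label{secbirk}

\begin{them}\label{caseI}
Let $(Y,\lambda)$ be nondegenerate, with infinitely many simple orbits and a transverse system of kind {\rm(I)}. Then \eqref{quad} holds.
\end{them}

\textbf{In view of Proposition \ref{katok}, we assume in this section that $\htop(X)=0$.}

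Here $f$ is a diffeomorphism of $\Sigma$ and $\tau_1\le T_0$. Let $S$ be the closed surface obtained by adding one point to each end of $\Sigma$, and let $\bar f$ be the extension of $f$ to a homeomorphism of $S$.

\begin{lem}\label{twist}
There is a finite invariant set $Z\supset S\setminus\Sigma$ with $\chi(S\setminus Z)<0$ for which the third alternative of Theorem \ref{nt} holds.
\end{lem}

\begin{proof}[\bf Proof of Lemma \ref{twist}]
An ergodic measure of positive entropy for $\bar f$ would give no mass to the finite set $S\setminus\Sigma$. Hence $\htop(\bar f)=0$ by Lemma \ref{abramov} and the variational principle.

Since $N(T)$ is finite for each $T$ and unbounded, and $\tau_1\le T_0$, the minimal periods of periodic points of $f$ are unbounded. Choose two periodic orbits of $f$ with minimal periods $n_2>n_1>2+2\,\mathrm{genus}(S)$, and let $Z$ be their union with $S\setminus\Sigma$. Suppose that $\bar f$ is isotopic relative to $Z$ to a homeomorphism $\psi$ of finite order. Then $\psi^{n_1}$ has at least $n_1$ fixed points and is not the identity. A nontrivial orientation preserving homeomorphism of finite order has only isolated fixed points, all of index one. Their number is therefore its Lefschetz number, which is at most $2+2\,\mathrm{genus}(S)$. This is a contradiction.
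\end{proof}

Give $F=S\setminus Z\subset\Sigma$ a complete hyperbolic metric of finite area, with universal cover $\mathbb H$. Let $\mathcal G$ be the group of all lifts to $\mathbb H$ of all powers of $f|_F$. Since $f$ has infinite order, there is a homomorphism $\deg\colon\mathcal G\to\Z$ which sends the lifts of $f^j$ to $j$. Its kernel is the deck group. Every element of $\mathcal G$ extends to a homeomorphism of the closed disc $\overline{\mathbb H}$, and the boundary values of a lift do not change during an isotopy (see \cite{CC}).

Realize the curves of Lemma \ref{twist} by geodesics and choose one of them, $c$. Let $\alpha$ generate the group of deck transformations which preserve a lift $\tilde c$ of $c$. The endpoints of $\tilde c$ cut $\partial\mathbb H$ into two open arcs $L_-$ and $L_+$. We identify each arc with $\R$ so that $\alpha$ acts by $x\mapsto x+1$. Let $\mathcal C$ be the centralizer of $\alpha$ in $\mathcal G$. An element $\gamma\in\mathcal C$ fixes both endpoints of $\tilde c$ and preserves both arcs. Let $\rho_\pm(\gamma)$ be its translation number on $L_\pm$.

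\begin{lem}\label{central}
There is $g\in\mathcal C$ of positive degree such that $\mathcal C$ is free abelian with basis $g,\alpha$. Moreover $\rho_-(g)\ne\rho_+(g)$.
\end{lem}

\begin{proof}[\bf Proof of Lemma \ref{central}]
Let $f^n$, $n>0$, be isotopic to the product of twists $\Theta$, supported in thin annuli around the geodesics, and let $e\neq0$ be the exponent of the twist along $c$. The preimage in $\mathbb H$ of the complement of the annuli has two components $\Omega_\pm$ adjacent to the strip around $\tilde c$. The complementary pieces have negative Euler characteristic, so $\Omega_\pm$ accumulates at some point of $L_\pm$. The lift of $\Theta$ which is the identity on $\Omega_-$ commutes with $\alpha$ and equals $\alpha^{e}$ or $\alpha^{-e}$ on $\Omega_+$. Lifting the isotopy, we obtain an element of $\mathcal C$ of degree $n$ with $\rho_-=0$ and $|\rho_+|=|e|$.

The elements of $\mathcal C$ of degree zero are the powers of $\alpha$. So any $g\in\mathcal C$ of least positive degree forms a basis with $\alpha$. On the abelian group $\mathcal C$ the maps $\rho_\pm$ are homomorphisms. They are distinct and agree on $\alpha$, so they differ on $g$.
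\end{proof}

Put $m=\deg g$, and name the arcs so that $\rho_-(g)<\rho_+(g)$. We call $\gamma=g^q\alpha^{-p}$ \emph{good} if $q\ge1$, $\gcd(p,q)=1$ and
\[
\rho_-(g)<\frac pq<\frac{\rho_-(g)+\rho_+(g)}2 .
\]
A good element satisfies
\begin{equation}\label{good}
\rho_-(\gamma)<0<\rho_+(\gamma),\qquad\rho_-(\gamma)+\rho_+(\gamma)>0 .
\end{equation}

\begin{lem}\label{fixed}
Every good $\gamma=g^q\alpha^{-p}$ fixes a point of $\mathbb H$ whose projection $z\in F$ satisfies $\operatorname{tr}df^{mq}(z)>2$.
\end{lem}

\begin{proof}[\bf Proof of Lemma \ref{fixed}]
The quotient $A=(\mathbb H\cup L_-\cup L_+)/\langle\alpha\rangle$ is a closed annulus. The homeomorphism $h$ of $A$ induced by $\gamma$ preserves the orientation and each boundary circle, so it is isotopic to the identity. Let $\hat\lambda$ be the pullback of $\lambda$ to the interior of $A$. Then $d\hat\lambda$ is an area form, and $h^*\hat\lambda-\hat\lambda$ is exact by \eqref{exact}.

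If an essential simple closed curve in the interior were disjoint from its image, the same would hold for a nearby smooth curve. That curve and its image would bound a compact annulus, of area zero by Stokes' theorem. This is impossible. By \eqref{good} and Theorem \ref{pb}, $\gamma$ has a fixed point.

The fixed points of $\gamma$ in $\mathbb H\cup L_-\cup L_+$ all lie in $\mathbb H$, and they project onto one Nielsen class of $h$. This class has index zero, because $h$ is homotopic to a map without fixed points and the index of a class is a homotopy invariant \cite[Chapter I]{Ji}. By nondegeneracy the class is finite, and the index of each of its points is the sign of $\det(1-df^{mq})=2-\operatorname{tr}df^{mq}\ne0$. As the class is nonempty, one of its points has index $-1$.
\end{proof}

\begin{cla}\label{conj}
If $\gamma,\gamma'$ are good and $u\gamma u^{-1}=\gamma'$ with $u\in\mathcal G$, then $u\in\mathcal C$. In particular $\gamma=\gamma'$.
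\end{cla}

\begin{proof}[\bf Proof of Claim \ref{conj}]
By \eqref{good}, the only fixed points of $\gamma$ or $\gamma'$ on $\partial\mathbb H$ are the endpoints of $\tilde c$. So $u$ preserves this pair of points, and $u\alpha u^{-1}=\alpha^{\pm1}$. If $u\alpha u^{-1}=\alpha^{-1}$, then $u$ exchanges the endpoints. Since it preserves the orientation, it also exchanges $L_-$ and $L_+$. Then $\rho_\pm(\gamma')=-\rho_\mp(\gamma)$, which contradicts the last inequality in \eqref{good}.
\end{proof}

\begin{proof}[\bf Proof of Theorem \ref{caseI}]
For each good $\gamma=g^q\alpha^{-p}$ choose a fixed point $\tilde z_\gamma$ as in Lemma \ref{fixed}, with projection $z_\gamma$. The stabilizer of $\tilde z_\gamma$ in $\mathcal G$ is infinite cyclic, with a generator $\gamma_0$ whose degree is the minimal period of $z_\gamma$. Since $\gamma$ is a power of $\gamma_0$, Claim \ref{conj} gives $\gamma_0\in\mathcal C$. As $\gcd(p,q)=1$, it follows that $\gamma_0=\gamma$. Hence $z_\gamma$ has minimal period $mq$, and the simple Reeb orbit through it is positive hyperbolic of period at most $mqT_0$.

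If $z_\gamma$ and $z_{\gamma'}$ lie on the same orbit, some $u\in\mathcal G$ sends $\tilde z_\gamma$ to $\tilde z_{\gamma'}$. It conjugates the stabilizers and preserves degrees, so $u\gamma u^{-1}=\gamma'$ and $\gamma=\gamma'$. Thus $N_+(T)$ is at least the number of good elements with $q\le T/(mT_0)$, and \eqref{farey} gives \eqref{quad}.
\end{proof}

\section{The case that the broken binding is nonempty}\label{secbroken}

This section and the next two are devoted to the following theorem.

\begin{them}\label{caseII}
Let $(Y,\lambda)$ be nondegenerate, with a transverse system of kind {\rm(II)}. Then \eqref{quad} holds.
\end{them}

\textbf{We fix such a system $(K,\Sigma)$ until the end of Section \ref{secentropy}.}

\subsection{Stable and unstable circles}

Let $k\subset K_b$ be an orbit. A component of $W^s(k)\setminus k$ is an invariant cylinder. By (c) it contains, close to $k$, a smooth circle which meets each of its trajectories once and transversely, and whose forward orbit avoids $\Sigma$. By (a) we can flow this circle backward until it first meets $\Sigma$. The result is a smooth embedded circle in $\Sigma$, which we call a \emph{stable circle}. Reversing time, we define \emph{unstable circles}. There are finitely many circles of each kind, and circles of the same kind are pairwise disjoint. By (b), their unions $C^s$ and $C^u$ satisfy
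\begin{equation}\label{circles}
C^s=\Sigma\setminus D_1,\qquad C^u=\Sigma\setminus f(D_1).
\end{equation}
The form $d\lambda$ vanishes on invariant surfaces. So the integral of $\lambda$ over one of these circles is, up to sign, the period of $k$ or twice that period. We orient each circle so that the integral is positive.

Each circle has two sides in $\Sigma$, which we call stable or unstable \emph{sides}. For a side $\sigma$ we use coordinates $(x,y)\in\R/\Z\times[-\epsilon_0,\epsilon_0]$ on a \emph{collar} of its circle, such that the circle is $\{y=0\}$ and is oriented by $x$, the side is $\{y>0\}$, and $d\lambda=\pm dx\wedge dy$. For the opposite side we use $(x,-y)$. Collars of distinct circles of the same kind are taken disjoint. We put
\[
A_\sigma(\epsilon)=\{0<y\le\epsilon\}.
\]

\begin{dfn}
A \emph{twisting map} from a side $\sigma$ to a side $\sigma'$ is a map $P\colon A_\sigma(\epsilon)\to A_{\sigma'}(\epsilon_0)$, for some $\epsilon>0$, which is the restriction of a positive power of $f$ and has a lift $(x,y)\mapsto(x',y')$, commuting with $x\mapsto x+1$, such that
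\begin{enumerate}
\item[\rm(T1)] $y'\to0$ and $x'-x\to+\infty$ uniformly as $y\to0$;
\item[\rm(T2)] $\partial x'/\partial y<0$;
\item[\rm(T3)] there is a neighborhood of $C^u$ in $\Sigma$ which, for every $z$, meets the trajectory segment from $z$ to $P(z)$ at most in its endpoints.
\end{enumerate}
\end{dfn}

We shall decrease $\epsilon$ freely. By (T1), the images of the circles $\{y=r\}$ are essential circles which tend to $\{y'=0\}$ as $r\to0$. Hence the image of $P$ contains $A_{\sigma'}(\epsilon')$ for some $\epsilon'>0$, and $P$ preserves the orientation given by the coordinates. As $P$ preserves area, $dx'\wedge dy'=dx\wedge dy$.

\begin{lem}\label{passage}
For every stable side $\sigma$ there are an unstable side $\sigma^+$ and a map $P_\sigma$ which, for any choice of collar coordinates as above, restricts to a twisting map from $\sigma$ to $\sigma^+$.
\end{lem}

\begin{proof}[\bf Proof of Lemma \ref{passage}]
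Let $k\subset K_b$ be the orbit to which $\sigma$ belongs. On a neighborhood of $k$, or on its double cover if $k$ is negative hyperbolic, choose coordinates $(\theta,a,b)\in\R/\Z\times[-1,1]^2$ in which the local stable and unstable manifolds are $\{b=0\}$ and $\{a=0\}$. A positive multiple of $X$ then has the form
\[
V=\partial_\theta-\mu_1a\,\partial_a+\mu_2b\,\partial_b
\]
with smooth functions $\mu_1,\mu_2$. Multiplying $a$ and $b$ by functions of $\theta$, we make $\mu_1,\mu_2$ positive on $k$. Shrinking the box and rescaling $a,b$, we arrange that $\mu_1,\mu_2\ge\mu$ for a constant $\mu>0$, and that their derivatives in $a$ and $b$ are at most $\mu/4$ in absolute value. We also arrange that the image of the box in $Y$ misses $C^u$ and the image of $\{ab=0\}$ misses $\Sigma$.

After changing the signs of $a$ and $b$, the flow carries a neighborhood in $\Sigma$ of the circle of $\sigma$ diffeomorphically to a neighborhood of $\{b=0\}$ in the face $\{a=1\}$, with $\sigma$ going to $\{b>0\}$. Likewise it carries a neighborhood of $\{a=0\}$ in the face $\{b=1\}$ to a neighborhood of an unstable circle. Let $\sigma^+$ be the side which corresponds to $\{a>0\}$. Under both diffeomorphisms, our orientations of the circles correspond to increasing $\theta$.

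The trajectory from $(\theta,1,b)$, $0<b<1$, leaves the box at a point $(\theta',a',1)$ with
\[
\theta'-\theta\ge\frac{\log(1/b)}{\max\mu_2},\qquad 0<a'\le e^{-\mu(\theta'-\theta)},
\]
where $\theta$ is lifted to $\R$. So the composition $P_\sigma$ of the three maps satisfies (T1). It is a power of $f$ by the remark after \eqref{proper}. For small $y$, the first and last parts of the trajectory meet $\Sigma$ only at $z$ and $P_\sigma(z)$, because this holds for the limiting segments in the invariant manifolds. The middle part lies in the box. This gives (T3).

For (T2), transport $\partial_y$ by the linearized flow and write it modulo $V$ as $v_a\partial_a+v_b\partial_b$. At the entrance to the box the slope $s=v_a/v_b$ is bounded uniformly for small $y$, since $\partial_y$ is transverse to the stable circle. In the box,
\[
\frac{ds}{d\theta}=-(\mu_1+\mu_2+a\,\partial_a\mu_1+b\,\partial_b\mu_2)s-a\,\partial_b\mu_1-b\,(\partial_a\mu_2)s^2 .
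\]
Thus $d|s|/d\theta\le-\mu|s|+\mu a/4$ as long as $|bs|\le1$. For small $y$ this condition holds throughout: $b$ stays small until $|s|\le1$, and $|s|\le1$ then persists. Since $a$ decays exponentially, the slope at the exit tends to $0$ uniformly as $y\to0$. At the exit our vector is congruent modulo $V$ to
\[
v_b\bigl(-\mu_2^{-1}\partial_\theta+(s+\mu_1\mu_2^{-1}a')\,\partial_a\bigr),
\]
which is tangent to the face $\{b=1\}$. Hence the direction of $dP_\sigma(\partial_y)$ tends uniformly to the tangent direction of the unstable circle. So $\partial x'/\partial y\ne0$ for small $y$, and the sign is negative by (T1).
\end{proof}

\subsection{Proof of Theorem \ref{main} under two propositions}

We call an unstable circle $C$ a \emph{connection} if, for some $n\ge0$, $C\subset D_n$ and $f^n(C)$ is a stable circle. In this case $f^n$ preserves the orientations of the circles by \eqref{exact}, and it carries each side $\sigma$ of $C$ to a stable side $f^n\sigma$. We call $(f^n\sigma)^+$ the \emph{successor} of $\sigma$. The map
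\[
Q_\sigma=P_{f^n\sigma}\circ f^n
\]
is a twisting map from $\sigma$ to its successor. Indeed, (T1) and (T2) follow from Lemma \ref{passage}, applied with the coordinates of $\sigma$ transported by $f^n$. Property (T3) persists because the compact sets $f(C),\dots,f^n(C)$ miss $C^u$, by \eqref{circles}.

\begin{dfn}
A \emph{polycycle} is a family of distinct sides $\sigma_i$ of connections, indexed by $i\in\Z/l$ with $l\ge1$, such that $\sigma_{i+1}$ is the successor of $\sigma_i$ for every $i$.
\end{dfn}

\begin{prp}\label{poly}
If there is a polycycle, then \eqref{quad} holds.
\end{prp}

\begin{prp}\label{nopoly}
If there is no polycycle, then $\htop(X)>0$.
\end{prp}

\begin{proof}[\bf Proof of Theorems \ref{caseII} and \ref{main} under Propositions \ref{poly} and \ref{nopoly}]
Theorem \ref{caseII} follows from these two propositions and Proposition \ref{katok}. Under the hypothesis of Theorem \ref{main} there are infinitely many simple orbits, by Theorem \ref{twoinf}. By Theorem \ref{cdr}, either Theorem \ref{caseI} or Theorem \ref{caseII} applies.
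\end{proof}

\section{Proof of Proposition \ref{poly}}\label{secpoly}

\subsection{Generating functions}

Let $(\sigma_i)_{i\in\Z/l}$ be a polycycle. Put $Q_i=Q_{\sigma_i}$ and fix a lift of each $Q_i$. The sets $A_i=A_{\sigma_i}(\epsilon)$ are pairwise disjoint. Choose $\epsilon$ so small that $Q_i$ is a twisting map on $A_i$, and that $A_0$ lies in all the neighborhoods given by (T3).

By (T1) and (T2) there is $d>0$ with the following property. Whenever $x'-x\ge d$, there are unique numbers $y_i(x,x')\in(0,\epsilon)$ and $y_i'(x,x')>0$ such that
\[
Q_i\bigl(x,y_i(x,x')\bigr)=\bigl(x',y_i'(x,x')\bigr).
\]
The functions $y_i$ and $y_i'$ are smooth, are invariant under $(x,x')\mapsto(x+1,x'+1)$, and tend to $0$ uniformly as $x'-x\to\infty$.

Since $Q_i$ preserves $dx\wedge dy$, the form $y_i\,dx-y_i'\,dx'$ is closed on the half-plane $\{x'-x\ge d\}$. Let $h_i$ be a primitive. Then
\begin{equation}\label{gen}
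\partial_1h_i=y_i,\qquad\partial_2h_i=-y_i',\qquad\partial_1\partial_2h_i<0,
\end{equation}
where the inequality is (T2). The difference $h_i(x+1,x'+1)-h_i(x,x')$ is constant, and it tends to $0$ as $x'-x\to\infty$. Hence it vanishes.

On each strip $\{d\le x'-x\le M\}$ the functions $y_i$ have a positive lower bound. So we can choose $d=M_0<M_1<\dots<M_l$ such that, for all $i$, all $0\le j<l$ and all $x''\ge x'+d$,
\begin{equation}\label{propagate}
x'-x>M_{j+1}\ \text{ and }\ y_i(x',x'')\le y_{i-1}'(x,x')\quad\Longrightarrow\quad x''-x'>M_j .
\end{equation}
We fix an integer $\kappa>lM_l$.

\subsection{Minimizing configurations}

Let $\rho=p/q\in[\kappa,\kappa+1)$ be in lowest terms, with $q\ge3$. Put
\begin{gather*}
\mathcal X=\{(x_i)_{i\in\Z}\mid x_{i+ql}=x_i+p,\ \ x_{i+1}-x_i\ge d\},\\
W(x)=\sum_{i=0}^{ql-1}h_i(x_i,x_{i+1}).
\end{gather*}
The set $\mathcal X$ contains $(i\rho/l)_i$. Both $\mathcal X$ and $W$ are invariant under $(x_i)\mapsto(x_i+1)$ and under $(x_i)\mapsto(x_{i+l})$. The quotient of $\mathcal X$ by the first map is compact, so $W$ attains its minimum. We must find a minimizer at which no constraint is active. To select it we use the device of the smallest minimizer, as in \cite{CL}.

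\begin{lem}\label{interior}
There is a minimizer $x$ of $W$ with $d<x_{i+1}-x_i\le\kappa+1$ for all $i$.
\end{lem}

\begin{proof}[\bf Proof of Lemma \ref{interior}]
The set $\mathcal X$ is closed under the termwise minimum $\wedge$ and maximum $\vee$, and
\begin{equation}\label{submod}
W(x\wedge u)+W(x\vee u)\le W(x)+W(u).
\end{equation}
To see this, compare the $i$-th terms. The two sides agree unless, up to exchanging $x$ and $u$, we have $x_i<u_i$ and $u_{i+1}<x_{i+1}$. In that case the left side minus the right side is the integral of $\partial_1\partial_2h_i<0$ over $[x_i,u_i]\times[u_{i+1},x_{i+1}]$, a rectangle contained in the domain of $h_i$.

Let $\mathcal M$ be the set of minimizers with $x_i\ge i\rho/l$ for all $i$. It is nonempty and closed, and by \eqref{submod} it is closed under $\wedge$. Hence a point $x\in\mathcal M$ which minimizes $x_0+\dots+x_{ql-1}$ is termwise the smallest element of $\mathcal M$. The configurations $(x_{i+l}-\kappa)_i$ and $(x_{i-l}+\kappa+1)_i$ also belong to $\mathcal M$. Therefore
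\begin{equation}\label{ordered}
\kappa\le x_{i+l}-x_i\le\kappa+1\quad\text{for all }i .
\end{equation}
In particular each gap $x_{i+1}-x_i$ is at most $\kappa+1$.

If $x_i-x_{i-1}>d$, we can decrease $x_i$ and its periodic copies slightly without leaving $\mathcal X$. Minimality and \eqref{gen} then give
\[
y_i(x_i,x_{i+1})-y_{i-1}'(x_{i-1},x_i)=\frac{\partial W}{\partial x_i}\le0 .
\]
By \eqref{propagate}, a gap larger than $M_{j+1}$ is thus followed by a gap larger than $M_j$. By \eqref{ordered}, one of the $l$ gaps preceding any given gap is at least $\kappa/l>M_l$. So every gap is larger than $M_0=d$.
\end{proof}

\begin{proof}[\bf Proof of Proposition \ref{poly}]
The minimizer $x$ of Lemma \ref{interior} is a critical point of $W$. By \eqref{gen}, the points $z_i=(x_i,y_i(x_i,x_{i+1}))\in A_i$ satisfy $Q_i(z_i)=z_{i+1}$. So they lie on a closed trajectory, which we follow from $z_0$ to $z_{ql}=z_0$. The gaps lie in $[d,\kappa+1]$, so $z_i$ lies in a compact subset of $A_i$ which does not depend on $p/q$. The period of the trajectory is therefore at most $Cq$, with $C$ independent of $p/q$.

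By (T3), its successive visits to $A_0$ are exactly the points $z_{jl}$. If $z_{jl}=z_0$ in $A_0$, then $x_{jl}=x_0+e$ for an integer $e$. Iterating the lifted maps gives $qe=jp$, so $q$ divides $j$. Hence the trajectory is a simple orbit. It determines $q$, as its number of visits to $A_0$, and $p$, as the total displacement under the lifted maps. So distinct fractions give distinct orbits.

Let $\mathcal H$ be the Hessian of $W$ at $x$ in the variables $x_0,\dots,x_{ql-1}$, and let $\Phi$ be the linearized return map of the orbit. The discrete Hill formula of MacKay and Meiss (\cite{MM}, see also \cite{BT}) states that
\[
\operatorname{tr}\Phi-2=\frac{\det\mathcal H}{\prod_{i=0}^{ql-1}\bigl(-\partial_1\partial_2h_i(x_i,x_{i+1})\bigr)} .
\]
At an interior minimum $\mathcal H$ is positive semidefinite, so $\operatorname{tr}\Phi\ge2$. Nondegeneracy excludes equality, and the orbit is positive hyperbolic. Now \eqref{farey} with $J=[\kappa,\kappa+1)$ gives \eqref{quad}.
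\end{proof}

\section{Proof of Proposition \ref{nopoly}}\label{secentropy}

\subsection{Free sides}

We call an unstable side $\sigma$ \emph{free} if for every $n$ there is $\epsilon>0$ with $A_\sigma(\epsilon)\subset D_n$.

\begin{lem}\label{free}
If there is a free side, then there is a polycycle.
\end{lem}

The proof uses the following consequence of the finite area and finite topology of $\Sigma$.

\begin{cla}\label{annulus}
For every $a>0$ there is an integer $N\ge1$ with the following property. Among any $N+1$ pairwise disjoint oriented smooth embedded circles in $\Sigma$, each with $\int\lambda\ge a/2$, there are two, $c$ and $c'$, which bound a compact annulus of area $|\int_c\lambda-\int_{c'}\lambda|$.
\end{cla}

\begin{proof}[\bf Proof of Claim \ref{annulus}]
The number of oriented isotopy classes in a family of disjoint noncontractible circles is bounded in terms of $\Sigma$. Two disjoint circles $c,c'$ in the same class bound an annulus with oriented boundary $\pm(c-c')$. A contractible circle of the family is the oriented boundary of a disc of area at least $a/2$. If there are more than $2\operatorname{area}(\Sigma)/a$ of these, two of the discs meet. As no component of $\Sigma$ is a sphere, these discs are nested, and we again obtain such an annulus. In both cases Stokes' theorem gives its area.
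\end{proof}

\begin{proof}[\bf Proof of Lemma \ref{free}]
Let $\sigma$ be a free side of an unstable circle $C$. Put $a=\int_C\lambda$ and take $N$ from Claim \ref{annulus}. In the coordinates of $\sigma$ let $c(r)=\{y=r\}$, oriented by $x$. Then $\int_{c(r)}\lambda=a\pm r$, with a sign independent of $r$.

\emph{Step 1: $C\cap D_N$ is empty.} Suppose that $z=(x_0,0)\in D_N$. By \eqref{circles}, the points $f(z),\dots,f^N(z)$ are not on $C$. Choose $0<\delta<\min(1/2,a/2)$ so small that $A_\sigma(\delta)$ and the square
\[
U=\{|x-x_0|<\delta,\ |y|<\delta\}
\]
lie in $D_N$, and that $f(U),\dots,f^N(U)$ miss $A_\sigma(\delta)$. Next choose $r_N,r_{N-1},\dots,r_0$ in this order, with $\delta^2>r_N>\dots>r_0>0$, so that
\[
c(r_m)\cap f^{n-m}(c(r_n))=\emptyset\qquad(0\le m<n\le N).
\]
This is possible because each $f^{n-m}(c(r_n))$ is compact and, by \eqref{circles}, disjoint from $C$. Since $f$ is injective, the circles $c_n=f^n(c(r_n))$ are pairwise disjoint. By \eqref{exact}, $\int_{c_n}\lambda=a\pm r_n$. So for some $m<n$ the circles $c_m$ and $c_n$ bound an annulus $B$ of area $r_n-r_m<\delta^2$.

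The open set $f^n(U)$ misses $c_m$, because $f^{n-m}(U)$ misses $c(r_m)$. It meets $c_n$ exactly in $f^n(U\cap c(r_n))$. Hence one of the two components of $f^n(U\setminus c(r_n))$ is contained in $B$. Each of them has area at least $2\delta(\delta-\delta^2)>\delta^2$, which is a contradiction.

\emph{Step 2: $C$ is a connection.} By Step 1 there is a largest $n\ge0$ with $C\cap D_n\ne\emptyset$. Let $J$ be a component of $C\cap D_n$; it is open in $C$. By \eqref{circles}, $f^n$ maps $J$ injectively into $C^s$. So \eqref{exact} shows that the oscillation of $\tau_n$ on $J$ is at most $\int_C|\lambda|+\int_{C^s}|\lambda|$. By \eqref{proper}, $J$ is also closed in $C$. Thus $J=C$, and $f^n(C)$ is a stable circle.

\emph{Step 3: the successor of $\sigma$ is free.} Write $Q_\sigma=f^j$ and let $\sigma'$ be the successor. Given $n$, take a small $\epsilon$ with $A_\sigma(\epsilon)\subset D_{n+j}$. Then $Q_\sigma(A_\sigma(\epsilon))$ lies in $D_n$ and contains some $A_{\sigma'}(\epsilon')$.

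The successor map therefore sends the finite nonempty set of free sides to itself. It has a periodic orbit, which is a polycycle.
\end{proof}

\subsection{Existence of crossings}

\textbf{In the rest of this section we assume that there is no polycycle.} By Lemma \ref{free}, no side is free.

\begin{lem}\label{cross}
Let $C$ be an unstable circle which is not a connection. Then there are $n\ge0$, a compact arc $I\subset C\cap D_n$ and a stable circle $C'$ such that $f^n(I)$ lies in the interior of the collar of $C'$ and has its endpoints strictly on opposite sides of $C'$.
\end{lem}

\begin{proof}[\bf Proof of Lemma \ref{cross}]
We construct two families of arcs in one collar. The arcs of the first family lie in an iterate of $C$, and their $\lambda$-integrals tend to $+\infty$. The arcs of the second lie in a preimage of $C^s$, and their $\lambda$-integrals are bounded above. Stokes' theorem then forces them to cross.

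\emph{Step 1: the first family.} The sets $D_j$ are open and the sides of $C$ are not free. So there is a largest $j$ with $C\subset D_j$. The circle $f^j(C)$ meets some stable circle $C_1$, and it is not contained in $C_1$ because $C$ is not a connection. Hence there are an arc $[z_0,z_1]\subset C$ and a side $\sigma_1$ of $C_1$ such that $f^j(z_1)\in C_1$ and $f^j$ maps $J=[z_0,z_1)$ into the domain of $P_{\sigma_1}$. Write $P_{\sigma_1}\circ f^j=f^l$ on $J$, where $l>j$, and put $\sigma=\sigma_1^+$. From here on we use the coordinates of $\sigma$.

The curve $\alpha=f^l(J)$ is an embedded ray in $A_\sigma(\epsilon_0)$ along which $y\to0$. Since $z_1\notin D_l$, \eqref{exact} and \eqref{proper} give
\begin{equation}\label{alpha}
\int_{f^l([z_0,z])}\lambda=\int_{[z_0,z]}\lambda+\tau_l(z)-\tau_l(z_0)\longrightarrow+\infty\qquad(z\to z_1).
\end{equation}

\emph{Step 2: the second family.} As $\sigma$ is not free, there is a largest $m\ge0$ such that $A_\sigma(\epsilon_1)\subset D_m$ for some $\epsilon_1>0$. Put
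\[
L=\{0<y<\epsilon_1\}\cap f^{-m}(C^s).
\]
This is a one-dimensional submanifold of the open annulus $\{0<y<\epsilon_1\}$, closed as a subset. By the maximality of $m$ and \eqref{circles}, $\inf_Ly=0$. Only finitely many components of $L$ are compact, since $f^m$ maps them onto distinct stable circles.

We claim that for all sufficiently small $\epsilon>0$ and all $r\in(0,\epsilon)$, some component of $L$ meets both $\{y>\epsilon\}$ and $\{y<r\}$. This is clear if $\inf y=0$ on one component. Otherwise $\sup y=\epsilon_1$ on every noncompact component, and these components come arbitrarily close to $\{y=0\}$, so the claim holds again.

Fix such an $\epsilon$ which is a regular value of $y|_L$ and is smaller than the value of $y$ at the initial point of $\alpha$. For a regular value $r\in(0,\epsilon)$, the compact one-manifold $L\cap\{r\le y\le\epsilon\}$ has a component $\beta_r$ which is an arc from $\{y=\epsilon\}$ to $\{y=r\}$, transverse to both circles. We orient it in this direction. By \eqref{exact} and $\tau_m\ge0$,
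\begin{equation}\label{beta}
\int_{\beta_r}\lambda=\int_{f^m(\beta_r)}\lambda-\int_{\beta_r}d\tau_m\le\int_{C^s}|\lambda|+\max_{\{y=\epsilon\}}\tau_m .
\end{equation}
The right side does not depend on $r$.

\emph{Step 3: comparison.} Let $\alpha_r$ be the subarc of $\alpha$ from its last point on $\{y=\epsilon\}$ to the first later point on $\{y=r\}$. By \eqref{alpha}, $\int_{\alpha_r}\lambda\to+\infty$ as $r\to0$.

The lifts of $\beta_r$ cut the strip $\R\times[r,\epsilon]$ into consecutive closed discs $E_i$, $i\in\Z$. Each has area $\epsilon-r$ and horizontal edges of length one. Suppose that a lift $\tilde\alpha_r$ of $\alpha_r$ lies in one $E_i$. Then $\tilde\alpha_r$, the left edge of $E_{i-1}$, and two horizontal segments of length at most two bound a disc in $E_{i-1}\cup E_i$. Stokes' theorem gives
\[
\Bigl|\int_{\alpha_r}\lambda-\int_{\beta_r}\lambda\Bigr|\le2\epsilon+4\max_{\{0\le y\le\epsilon\}}|\lambda(\partial_x)| .
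\]
For small $r$ this contradicts \eqref{beta}. Fix such an $r$. Then $\tilde\alpha_r$ lies in no $E_i$, so it has points strictly on both sides of some lift of $\beta_r$.

Let $C'$ be the stable circle which contains $f^m(\beta_r)$. The map $f^m$ sends a thin tubular neighborhood of $\beta_r$ in $\{r\le y\le\epsilon\}$ into the interior of the collar of $C'$, and it sends the two sides of $\beta_r$ to the two sides of $C'$. By the preceding paragraph, some subarc of $\alpha_r$ lies in this neighborhood and has its endpoints strictly on opposite sides of $\beta_r$. This subarc is $f^l(I)$ for a compact arc $I\subset J$, and the lemma holds with $n=l+m$.
\end{proof}

\subsection{A topological horseshoe}

\begin{proof}[\bf Proof of Proposition \ref{nopoly}]
Since there is no polycycle, taking successors of any unstable side leads after finitely many steps, possibly none, to a side of a circle which is not a connection. In particular such circles exist.

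Let $C$ be one of them. Take $n,I,C'$ from Lemma \ref{cross} and choose a side $\sigma$ of $C'$. Starting from $\sigma^+$, take successors until a side of a circle $\hat C$ which is not a connection is reached. Let $P$ be the composition of $P_\sigma$ with the twisting maps of these steps. It is a positive power of $f$, it maps some $A_\sigma(\epsilon)$ into the collar of $\hat C$, and it satisfies (T1).

The map $C\mapsto\hat C$ of a finite set has a periodic orbit $(C_i)_{i\in\Z/s}$. Denote the corresponding data by $n_i,I_i,\sigma_i,P_i$. In the collar of $C_i$ consider the rectangle $R_i=I_i\times[-\eta,\eta]$. If $\eta$ is small, then $R_i\subset D_{n_i}$ and $f^{n_i}(R_i)$ lies in the collar of $\sigma_i$. Moreover the function $w_i=y\circ f^{n_i}$ on $R_i$, where $y$ is the coordinate of $\sigma_i$, is positive on one vertical edge and negative on the other. Choose $\epsilon>0$ so small that, for all $i$, we have $w_i>\epsilon$ on the first edge, and $P_i$ maps $A_{\sigma_i}(\epsilon)$ into the part $\{|y|\le\eta\}$ of the collar of $C_{i+1}$.

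On $R_i'=\{0<w_i\le\epsilon\}$ put $G_i=P_i\circ f^{n_i}=f^{N_i}$. Since $R_i$ is simply connected, $f^{n_i}|_{R_i}$ lifts to the universal cover of the collar. Composing with a lift of $P_i$, we lift the $x$-coordinate of $G_i$ to a continuous function $\xi_i\colon R_i'\to\R$. By (T1), $\xi_i\to+\infty$ as $w_i\to0$. Choose two distinct lifts $I^0,I^1\subset\R$ of the arc $I_{i+1}$, both to the right of $\max_{\{w_i=\epsilon\}}\xi_i$, and put
\[
H_i^e=\xi_i^{-1}(I^e)\qquad(e=0,1).
\]
These are disjoint compact subsets of $R_i$, and $G_i(H_i^e)\subset R_{i+1}$.

A path in $R_i$ which joins the vertical edges contains a half-open subpath in $R_i'$ which starts on $\{w_i=\epsilon\}$ and along which $w_i\to0$. Along it $\xi_i$ passes through the whole of $I^0$ and of $I^1$. So, for each $e$, the path has a subpath in $H_i^e$ whose image under $G_i$ joins the vertical edges of $R_{i+1}$. By induction and compactness, for every $(e_i)_{i\ge0}\in\{0,1\}^{\mathbb N}$ there are points $z_i\in H_i^{e_i}$ with $z_{i+1}=G_i(z_i)$ for all $i\ge0$.

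Let $\Lambda$ be the set of all initial points $z_0$ of such sequences, and put $N=N_0+\dots+N_{s-1}$. Then $\Lambda$ is compact and $f^N(\Lambda)\subset\Lambda$. The map $z_0\mapsto(e_i)$ is a continuous surjection which semiconjugates $f^N|_\Lambda$ to the $s$-th power of the full shift. Hence $f$ has positive topological entropy on the compact forward invariant set $\bigcup_{0\le j<N}f^j(\Lambda)\subset D_1$, on which $\tau_1$ is bounded. The variational principle and Lemma \ref{abramov} give $\htop(X)>0$.
\end{proof}

This completes the proof of Theorem \ref{main}.

\section{Proof of Theorem \ref{sharp}}\label{secsharp}

\subsection{A family of contact forms}

Put $u(y)=\sqrt2(1-y)+(1-y^2)/2$ and consider the strictly convex hypersurface
\[
Y=\{(z_1,z_2)\in\mathbb C^2\mid\pi|z_2|^2=u(\pi|z_1|^2)\}.
\]
On $Y\cap\{z_1z_2\ne0\}$ we use the coordinates $y=\pi|z_1|^2$, $x=\arg z_1/2\pi$ and $t=\arg z_2/2\pi$. The standard contact form is then $y\,dx+u(y)\,dt$. The two circles $\{z_1z_2=0\}$ are elliptic orbits. All their covers are nondegenerate, because $u'(0)$ and $u'(1)$ are irrational.

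We consider the contact forms
\[
\lambda_G=y\,dx+G(t,x,y)\,dt,
\]
where $G-u$ has compact support in $\{0<y<1\}$ and $G-yG_y>1$. The function $G=u$ satisfies this inequality. The Reeb vector field of $\lambda_G$ is
\[
(G-yG_y)^{-1}(\partial_t-G_y\partial_x+G_x\partial_y).
\]
So the return map $f_G$ of the annulus $\mathbb A=\{t=0\}=\R/\Z\times(0,1)$ is the time-one map of a Hamiltonian isotopy $g^t$. An orbit of $f_G$ of minimal period $n$ corresponds to a simple Reeb orbit of period at least $n$. We have $f_u(x,y)=(x+\sqrt2+y,y)$.

Let $\psi$ be the time-one map of a compactly supported Hamiltonian $F_t$ on $\mathbb A$, reparametrized to vanish for $t$ near $0$ and $1$. If $F$ is small, then
\begin{equation}\label{compose}
f_G\circ\psi=f_{G'},\qquad G'(t,\cdot)=G(t,\cdot)+F_t\circ(g^t)^{-1}.
\end{equation}
If $F\to0$ in $C^\infty$ with support in a fixed compact set, then $\lambda_{G'}\to\lambda_G$ in $C^\infty$.

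\begin{dfn}
A \emph{band} of order $n$ for $f=f_G$ is an open annulus $B\subset\mathbb A$ such that $B,f(B),\dots,f^{n-1}(B)$ are pairwise disjoint, $f^n(B)=B$, and
\[
f^n(x,y)=(x+\omega(y),y),\qquad\omega'\text{ nowhere zero},
\]
in some area preserving coordinates $(x,y)\in\R/\Z\times J$ on $B$, with $J$ an open interval. A circle $\{y=y_0\}$ with $\omega(y_0)=p/q$ in lowest terms is a \emph{resonance} of period $nq$.

We call $f$ \emph{tame} if it is equipped with a finite nonempty set of bands whose $f$-orbits are pairwise disjoint, such that outside these orbits $f$ has only finitely many periodic orbits, and these are nondegenerate together with all their iterates. We call them the \emph{isolated} orbits.
\end{dfn}

The map $f_u$ is tame, with the single band $\mathbb A$. It has no isolated orbit, and at most $N^2$ resonances of period at most $N$.

\subsection{Removing one resonance}

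\begin{lem}\label{remove}
Let $f=f_G$ be tame, choose one of its resonances, and let $\eta>0$. There is $G'$, with $\lambda_{G'}$ arbitrarily $C^\infty$-close to $\lambda_G$, such that $f'=f_{G'}$ is tame and the following hold.
\begin{enumerate}
\item The isolated orbits of $f'$ are those of $f$ and two new ones, whose period is that of the chosen resonance.
\item The resonances of $f'$ form two families. The first is in period preserving bijection with the resonances of $f$ other than the chosen one. For every $N$, the second has at most $\eta N^2$ members of period at most $N$.
\end{enumerate}
\end{lem}

\begin{proof}[\bf Proof of Lemma \ref{remove}]
Let the resonance be $\{y=0\}$ in a band $B$ of order $n$, with $\omega(0)=p/q$. Replacing $y$ by $-y$ if necessary, we assume $\omega'>0$. For a function $H$ on $B$ let $\varphi_H^t$ be the flow of $\dot x=H_y$, $\dot y=-H_x$. Put $h(y)=\int_0^y(\omega-p/q)$ and $R(x,y)=(x+p/q,y)$, so that $f^n=R\circ\varphi_h^1$ on $B$. Take a compactly supported function $\chi\colon J\to[0,1]$ equal to $1$ near $0$, and put
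\[
H=h(y)+\frac{\epsilon^2}{2}\chi(y)\sin^2(\pi qx),\qquad\psi=(\varphi_h^{1})^{-1}\circ\varphi_H^1 .
\]
Extend $\psi$ by the identity and let $f'=f\circ\psi$. By \eqref{compose}, $f'=f_{G'}$ with $\lambda_{G'}\to\lambda_G$ as $\epsilon\to0$. Nothing changes outside the orbit of $B$. On $B$ we have $(f')^n=R\circ\varphi_H^1$, and $R$ commutes with $\varphi_H^t$. For small $\epsilon$ we have $H_{yy}>0$ on $B$, the function $H_y$ has the sign of $y$, and $\chi=1$ near $\{H\le\epsilon^2/2\}$. We examine three regions.

\emph{The region $H>\epsilon^2/2$.} It consists of two annuli $B_\pm\subset\{\pm y>0\}$, foliated by the curves $H=E$, which are graphs over $\R/\Z$. Such a curve has period $\mathcal T_\pm(E)=\int_0^1dx/|H_y|$ under $\varphi_H^t$. At fixed $x$ we have $d|H_y|/dE=H_{yy}/|H_y|>0$, so $\mathcal T_\pm'<0$. Also $\mathcal T_\pm\to\infty$ as $E\to\epsilon^2/2$. In action-angle coordinates on $B_\pm$, with the angle increasing with $x$, the map $R$ is the rotation by $p/q$. Hence $B_\pm$ is a band of order $n$ with frequency $p/q\pm1/\mathcal T_\pm$. Since $H=h$ near the ends of $B$, the two frequency ranges are the two components of $\omega(J)\setminus\{p/q\}$. The resonances of $B_\pm$ and of the unchanged bands form the first family.

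\emph{The level $H=\epsilon^2/2$.} It consists of $q$ saddles and their separatrices. Its only periodic points are the saddles, which form one hyperbolic orbit of $f'$ of period $nq$.

\emph{The region $H<\epsilon^2/2$.} It consists of $q$ discs which $R$ permutes cyclically, and $(f')^{nq}=\varphi_H^q$ on each of them. Their centers form one orbit of period $nq$. Near $y=0$ write $h(y)=w^2/2$ with a smooth coordinate $w$, and $dy=m(w)\,dw$ with $m>0$. In the disc centered at the origin, the curve $H=\epsilon^2k^2/2$, $0<k<1$, is given by $\sin(\pi qx)=k\sin\vartheta$ and $w=\epsilon k\cos\vartheta$. Since $\dot x=w/m(w)$, its period is
\[
\mathcal T(k)=\frac1{\pi q\epsilon}\int_0^{2\pi}\frac{m(\epsilon k\cos\vartheta)}{\sqrt{1-k^2\sin^2\vartheta}}\,d\vartheta .
\]
The integral does not change if $m$ is replaced by its even part, whose derivative is $O(|w|)$. Differentiating, and using $\cos^2\vartheta\le\sqrt{1-k^2\sin^2\vartheta}$, we get
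\[
\pi q\epsilon\,\mathcal T'(k)\ge\pi k\min_{|w|\le\epsilon}m(w)-C\epsilon^2k,
\]
with $C$ independent of $k$ and $\epsilon$. Thus $\mathcal T'>0$ on $(0,1)$ for small $\epsilon$, and $\mathcal T$ increases from $2m(0)/(q\epsilon)$ to $\infty$. In action-angle coordinates the punctured disc is therefore a band of order $nq$, with frequency range $(0,\omega_0)$, where $\omega_0=q^2\epsilon/(2m(0))$.

Choose $\epsilon$ so that $\omega_0$ is irrational and less than $\eta$. The orbit of the centers has rotation number $\omega_0$ up to sign, so all its iterates are nondegenerate, and $f'$ is tame. The resonances of the punctured disc form the second family. Those of period at most $N$ correspond to distinct fractions in $(0,\omega_0)$ with denominator at most $N$. There are at most $\sum_{b\le N}\omega_0b\le\eta N^2$ of these.
\end{proof}

\subsection{Passing to the limit}

\begin{proof}[\bf Proof of Theorem \ref{sharp}]
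Put $G_0=u$. For $j\ge1$ we obtain $G_j$ from $G_{j-1}$ by applying Lemma \ref{remove}, with $\eta=2^{-j}$, to a resonance of least period. The sizes of the perturbations are specified below. Write $f_j=f_{G_j}$ and $\lambda_j=\lambda_{G_j}$.

Let $\nu_j(N)$ be the number of isolated orbits of $f_j$ of period at most $N$, plus twice the number of resonances of period at most $N$. Then $\nu_0(N)\le2N^2$, and $\nu_j(N)\le\nu_{j-1}(N)+2^{1-j}N^2$ by the lemma. Hence
\begin{equation}\label{nu}
\nu_j(N)\le4N^2\quad\text{for all }j\text{ and }N .
\end{equation}
Let $n_j$ be the least period of a resonance of $f_j$. Fix $N$. Once $2^{-j}N^2<1$, no step creates a resonance of period at most $N$, and each step removes one as long as any remains. Therefore $n_j\to\infty$.

Let $\mathcal O_L$ be the set of contact forms on $Y$ all of whose periodic orbits of period at most $L$, simple or not, are nondegenerate. It is open in the $C^\infty$ topology, and $\lambda_j\in\mathcal O_{n_j-1}$. Fix a complete metric for this topology on the space of $1$-forms. Since each perturbation can be arbitrarily small, we can carry out the construction together with a choice of closed balls $\mathcal B_j$, centered at $\lambda_j$ and of radius at most $2^{-j}$, such that
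\[
\mathcal B_j\subset\mathcal O_{n_j-1},\qquad\mathcal B_{j+1}\subset\operatorname{int}\mathcal B_j .
\]
We take $\mathcal B_0$ so small that, by Gray's theorem, each of its elements is diffeomorphic to the standard contact form of a strictly convex hypersurface. The form $\lambda_1$ has four nondegenerate simple orbits, and we take $\mathcal B_1$ so small that they persist throughout $\mathcal B_1$.

The limit $\lambda=\lim\lambda_j$ lies in every $\mathcal B_j$. It is therefore nondegenerate and has at least four simple orbits. Theorem \ref{main} gives $N_+(T)\ge cT^2$ for large $T$.

For the upper bound, fix $T$. For large $j$, the finitely many simple orbits of $\lambda$ of period at most $T$ continue to distinct nondegenerate simple orbits of $\lambda_j$ of period at most $T+1$. An orbit through a resonance is degenerate. So each of these orbits is one of the two circles $\{z_1z_2=0\}$, or comes from an isolated orbit of $f_j$ of period at most $T+1$. By \eqref{nu}, $N(T)\le2+4(T+1)^2$.
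\end{proof}

\end{document}
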